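# The m = 3 amplituhedron is a ball, and signs describe the amplituhedron only for m ≤ 4

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let k, m ≥ 1 and n ≥ k+m. Let Z be a (k+m)×n matrix with positive maximal minors, columns Z₁,…,Zₙ and row span W. The amplituhedron is 𝒜_{n,k,m}(Z) = {Z(V) : V ∈ Gr^{≥0}_{k,n}}. Karp and Williams [KW] identify it with

B(W) = {V^⊥ ∩ W : V ∈ Gr^{≥0}_{k,n}} ⊂ Gr_m(W).

The Plücker coordinates of V^⊥ ∩ W are the *twistor coordinates* ⟨Y I⟩ = det(Y, Z_I) of Y = Z(V), where |I| = m.

Write var(v) for the number of sign changes of v, ignoring zeros. Write var⁺(v) for the largest number obtainable by assigning signs to the zeros. Then B(W) is contained in

S(W) = {X ∈ Gr_m(W) : var⁺(v) ≥ k for all nonzero v ∈ X}.

For m = 1, Karp and Williams prove that B(W) = S(W), that this set is the bounded complex of the arrangement cut out by the twistor coordinates, and that it is a closed ball. They ask whether B(W) = S(W) for all m [KW, Problem 3.17]. Arkani-Hamed, Thomas and Trnka [AHTT] conjectured a related description, for all m, by the signs of twistor coordinates.

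**Previous results.** To my knowledge, the amplituhedron was known to be a closed ball for every Z in these cases:

- k = 1, where it is a polytope;
- m = 1 [KW], m = 2 (Hernandez Juan [HJ]) and m = 4 (Lam [L]);
- n−k−m ≤ 2 (Bloch and Karp [BK], extending [GKL] and [BGPZ]).

For other parameters it was known only for special Z [GKL, BK]. The description of [AHTT] was proved for m = 2 in [PSW] and for m = 4 by Galashin [Ga].

**Theorem A.** For every positive Z, the amplituhedron 𝒜_{n,k,m}(Z) is homeomorphic to a closed ball of dimension km if

1. m = 3, with n and k arbitrary; or
2. n−k−m = 3, with k and m arbitrary.

Thus the ball theorem now holds whenever m ≤ 4 or n−k−m ≤ 3.

**Theorem B.**

1. If m ≤ 4, then B(W) = S(W).
2. Let m ≥ 5, k ≥ 2 and n > k+m. For every positive Z there are Y₁ ∈ 𝒜_{n,k,m}(Z) and Y₂ ∉ 𝒜_{n,k,m}(Z) whose twistor coordinates are all nonzero and have the same signs.

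The signs of the Plücker coordinates of X determine the sign vectors occurring in X, so B(W) ≠ S(W) in case (2). Equality is classical when k = 1 or n = k+m. Theorem B therefore settles the Karp–Williams problem for all parameters and all Z. It also disproves the conjecture of [AHTT], and every other description by twistor signs, for each m ≥ 5. In part (1) the new case is m = 3; the cases m = 2, 4 are short deductions from [PSW] and [Ga].

Lam's proof for m = 4 rests on a tiling that is independent of Z. We use no tiling for m = 3. Instead we place the m = 3 amplituhedron between those for m = 4 and m = 2, and use a duality with simple plane polygons. The ball conjecture remains open when k ≥ 2, m ≥ 5 and n−k−m ≥ 4.

## 2. Preliminaries

We abbreviate "totally nonnegative" to TNN and call totally positive subspaces *positive*. We use these standard facts.

**(P1)** [GK; KW, Theorem 3.4] An r-plane V is TNN iff var ≤ r−1 on V, iff var⁺ ≥ r on V^⊥∖0. It is positive iff var⁺ ≤ r−1 on V∖0, iff var ≥ r on V^⊥∖0.

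**(P2)** [KW, Lemma 3.7] A positive r-plane realizes every sign vector with var⁺ ≤ r−1.

**(P3)** [KW, Lemmas 3.3 and 6.9] Every positive subspace belongs to a complete flag of positive subspaces.

**(P4)** [GK] If g is a totally positive matrix and v ≠ 0, then var⁺(gv) ≤ var(v). Also, g sends TNN subspaces to positive ones.

Let 𝔧 be the space of tridiagonal n×n matrices, and let 𝔧₊ be the open cone of those with positive sub- and superdiagonals.

**(P5)** If ġ = gτ(t) with τ(t) ∈ 𝔧₊ continuous and g(0) = 1, then g(t) is totally positive for t > 0. Indeed, the minors of each size satisfy an irreducible linear system with nonnegative off-diagonal coefficients.

Fix a symmetric τ₀ ∈ 𝔧₊ and put g_t = exp(tτ₀). Let O(W) be the interior of B(W) in Gr_m(W), let F(W) = B(W)∖O(W), and let

G(W) = {X ∈ Gr_m(W) : var(v) ≥ k for all nonzero v ∈ X}.

The inequalities defining G(W) are open conditions on X, and O(W) ⊂ G(W) by [KW, Proposition 3.20].

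**Lemma 1.** Let V be a TNN k-plane and u ∈ V + W^⊥. Suppose u is supported on {1,…,m}, or that m ≥ 2 and u is supported on some {i, i+1}. Then u ∈ V.

*Proof.* Write u = u′ + κ with u′ ∈ V and κ ∈ W^⊥. Outside the given index set, κ equals −u′. Hence var(κ) ≤ k−1+m, and κ = 0 by (P1). ∎

## 3. Sign variation for m ≤ 4

Represent X ∈ Gr_{m,n} by a matrix with columns z₁,…,zₙ ∈ ℝ^m. Extend the columns, and all vectors of X, by z_{i+n} = (−1)^{k−1}z_i. Write ⟨i₁,…,i_m⟩ = det(z_{i₁},…,z_{i_m}).

A *completion* of v assigns signs to its zeros. Let c be the number of sign changes of a completion over one period. This is its ordinary sign variation, rounded up to the parity of k+1. Therefore, for X ∈ G(W) and nonzero v ∈ X,

- c = k+1 if m = 2;
- c ∈ {k+1, k+3} if m = 3 or 4.

A *tangency* of v is either two consecutive zeros, or one zero between nonzero entries of equal sign. A tangency gives two completions whose values of c differ by 2. If n ≥ 5, two tangencies with disjoint zero sets give values differing by 4; this includes four consecutive zeros. Hence:

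**(∗)** If X ∈ G(W), a nonzero v ∈ X has no tangency when m = 2. It has no two disjoint tangencies when m = 3 or 4 and n ≥ 5.

### Even m

For m = 2, the *boundary minors* are the ⟨i,i+1⟩. For m = 4, they are the ⟨i,i+1,j,j+1⟩ with 2 ≤ j−i ≤ n−2. Let T_m ⊂ Gr_{m,n} be the set where

- the boundary minors are nonzero and have a common sign; and
- the sequence (⟨1,…,m−1,j⟩)_{j=m,…,n} has k sign changes.

We use two known theorems.

- [PSW] T₂ ∩ Gr₂(W) ⊂ B(W).
- [Ga] Every X ∈ T₄ is orthogonal to a TNN k-plane. Galashin's BCFW tiling of the ambient momentum-twistor amplituhedron T₄ gives this on a dense subset, and compactness of Gr^{≥0}_{k,n} gives the rest.

Suppose the boundary minors are positive. Modulo z₁,…,z_{m−2}, the vectors z_{m−1},…,zₙ lie in a plane and rotate positively, in steps smaller than π. Their total angle Θ is not a multiple of π, because ⟨1,…,m−1,n⟩ is a boundary minor up to sign. The number of sign changes in the definition of T_m is ⌊Θ/π⌋. So T_m is a union of components of the set where no boundary minor vanishes.

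**Lemma 2.** For m = 2, 4 we have G(W) ⊂ T_m.

*Proof.* Let m = 4. If a boundary minor vanished, some nonzero v ∈ X would have two disjoint tangencies. If ⟨i−1,i,j,j+1⟩ and ⟨i,i+1,j,j+1⟩ were boundary minors of opposite sign, then ⟨i,·,j,j+1⟩ would have two disjoint tangencies. The same applies to a step in j. So by (∗) all boundary minors have one sign. For m = 2 the argument is the same, with one tangency.

The nonzero vector ⟨1,…,m−1,·⟩ begins with m−1 zeros and has var⁺ ≤ k+m−1. So its variation is at most k, hence exactly k. ∎

### The polygon for m = 3

**Proposition 3.** Let m = 3 and n ≥ k+4. Let X ∈ G(W) have all Plücker coordinates nonzero. Then X is orthogonal to a TNN k-plane, and the sequence (⟨i−1,i,i+1⟩)_{i=2,…,n−1} has at most k sign changes.

*Proof.* Choose a positive hyperplane W′ ⊂ W and a 2-plane X′ ⊂ X ∩ W′. Then X′ ∈ G(W′). By Lemma 2 we can write z_i = (y_i, x_i) ∈ ℝ²×ℝ with det(y_i, y_{i+1}) > 0 for all i ∈ ℤ.

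For P ∈ ℝ², define the nonzero vector v_P ∈ X by v_P(i) = x_i − P·y_i. It has at most two zeros per period. Let P_i be the point for which v_P vanishes at i and i+1. Then P_{i+n} = P_i, and

P_i − P_{i−1} = λ_i y_i^⊥,

where y^⊥ is y rotated by π/2, and λ_i has the sign of f_i := ⟨i−1,i,i+1⟩.

*The polygon P₁…Pₙ is simple.* Consecutive edges are not parallel. If P lies on the edge [P_{i−1}, P_i], then v_P(i) = 0 and v_P(i−1)v_P(i+1) ≥ 0, because y_i^⊥ has opposite signs on y_{i−1} and y_{i+1}. A point on two nonadjacent edges would thus give two disjoint tangencies, contrary to (∗).

*It is not convex.* Suppose it were, and write its outward normals as ε_i y_i with ε_i = ±1. Consecutive normals have determinants of constant sign, so ε_iε_{i+1} is constant. For P inside the polygon, v_P(i) has sign ε_i. So var(v_P) is 0 or n−1, whereas 1 ≤ k ≤ var(v_P) ≤ k+2 < n−1.

*Lifting to m = 4.* We use the infinitesimal carpenter's rule theorem [CDR, Theorem 3]. For a simple nonconvex polygon without straight angles, there are R_i ∈ ℝ² such that (P_i−P_j)·(R_i−R_j) is zero for adjacent vertices and positive for distinct nonadjacent ones.

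Then R_i − R_{i−1} is parallel to y_i, so we may put

w_i = det(R_i, y_i) = det(R_{i−1}, y_i), ẑ_i = (y_i, x_i, w_i) ∈ ℝ⁴.

Both ẑ_i and ẑ_{i+1} lie on the graph of y ↦ (P_i·y, det(R_i,y)). A block determinant computation gives

det(ẑ_i, ẑ_{i+1}, ẑ_j, ẑ_{j+1}) = det(y_i,y_{i+1}) det(y_j,y_{j+1}) (P_j−P_i)·(R_j−R_i).

So all boundary minors of the resulting 4-plane X̂ ⊃ X are positive.

The vector v_{P₁} begins with two zeros, so it has exactly k sign changes. Hence the angle Θ of X̂ satisfies (k−1)π < Θ < (k+1)π. The boundary minor ⟨2,3,n,n+1⟩ = (−1)^k⟨1,2,3,n⟩ is positive, so (−1)^k sin Θ > 0. Thus ⌊Θ/π⌋ = k and X̂ ∈ T₄. Galashin's theorem gives a TNN k-plane orthogonal to X̂, hence to X.

*Counting sign changes of f.* Let θ_i ∈ (0,π) be the angle from y_i to y_{i+1}. Since c = k+1 on X′, the θ_i sum to (k+1)π over a period. The polygon turns at P_i by θ_i if f_if_{i+1} > 0, and by θ_i − π otherwise. A simple polygon has total turning ±2π. So f_if_{i+1} < 0 for at most k+3 indices i in a period.

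Three of these indices are 1, n−1 and n. For each of them, the two zeros of v_{P_i} are at the ends of [n]. So v_{P_i} has exactly k sign changes on i+2,…,i+n−1. It therefore has opposite signs at i−1 and i+2, which says f_if_{i+1} < 0. At most k indices remain. ∎

**Proof of Theorem B(1).** The case m = 1 is [KW, Corollary 3.19], and n = k+m is (P1). Otherwise let X ∈ S(W). For small t > 0, the space g_t^{−1}W is positive, and g_t^{−1}X ∈ G(g_t^{−1}W) by (P4). So X is a limit of planes with nonzero Plücker coordinates, each lying in G(W̃) for some positive W̃.

Each of these planes is orthogonal to a TNN k-plane, by Lemma 2 and the quoted theorems, or by Proposition 3. By compactness, X ⊥ V for some TNN V. Comparing dimensions gives X = V^⊥ ∩ W. ∎

**Corollary 4.** Let m ≤ 4.

1. O(W) = G(W) = {V^⊥ ∩ W : V positive}. This set is connected and dense in B(W).
2. For m = 2, 4, it equals T_m ∩ Gr_m(W).
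3. For m = 3 and n ≥ k+4, every X ∈ B(W) satisfies var((⟨i−1,i,i+1⟩)_{i=2,…,n−1}) ≤ k.

*Proof.* If X ∈ G(W), then g_tX ∈ G(g_tW) for small t > 0. So g_tX ⊥ V for some TNN V, and X is orthogonal to the positive plane g_tV. The map V ↦ V^⊥ ∩ W is a submersion, so it sends positive planes into O(W) ⊂ G(W). This proves (1).

Part (2) follows because T_m ∩ Gr_m(W) is open and lies between G(W) and B(W). Part (3) follows from the approximation above, since var is lower semicontinuous. ∎

## 4. Projections

Call a closed subset F of a space K *negligible* if U∖F → U is a weak homotopy equivalence for every open U ⊂ K. In that case, if U is contractible and p ∈ F, then U∖p is weakly contractible. We need three results from topology. Recall that compact semialgebraic sets can be triangulated compatibly with finitely many semialgebraic subsets.

**(T1)** [Sm] A continuous semialgebraic surjection of compact semialgebraic sets with contractible fibres is a weak equivalence over every open set.

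**(T2)** [Si, §6] A proper topological submersion whose fibres are manifolds, possibly with boundary, is a locally trivial bundle.

**(T3)** Let (K,F) be a compact polyhedral pair. Suppose F is negligible and K∖F is a manifold of dimension D ≥ 6 without boundary. Then:

- F is a polyhedral homology (D−1)-manifold.
- If all vertex links of F are simply connected, then K is a manifold with boundary F.
- If, in addition, K is contractible and F is simply connected, then K is a closed ball.

To obtain (T3), note that negligibility makes the local homology of K vanish along F and makes F 1-LCC in K. The first two assertions are then the standard recognition and collaring theorems of Edwards, Cannon and Ferry, as collected in [L, Lemma 2.3, Theorems 2.4 and 2.6]. The last is the topological h-cobordism theorem.

In Sections 4–6 assume n ≥ k+4. Fix positive subspaces W₁ ⊂ W₂ ⊂ W₃ ⊂ W₄ with dim W_j = k+j. By (P3), W₃ can be arbitrary. Write B_j, O_j, F_j for B(W_j), O(W_j), F(W_j).

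The map π(X) = X ∩ W_{j−1}, defined for X ⊄ W_{j−1}, is an affine bundle of rank k. Explicitly, fix a functional ζ on W_j with kernel W_{j−1}. The fibre over X′ consists of the planes X′ + ℝx with ζ(x) = 1.

Since π(V^⊥ ∩ W_j) = V^⊥ ∩ W_{j−1}, Corollary 4 gives π(B_j) = B_{j−1} and π(O_j) = O_{j−1}. Theorem B(1) and (P4) also give, for X ∈ Gr_j(W_j),

X ∈ B_j ⇔ g_t^{−1}X ∈ O(g_t^{−1}W_j) for all small t > 0.  (1)

The same equivalence holds with B in place of O.

**Lemma 5.** For j = 2, 4, the fibres of O_j → O_{j−1} and of B_j → B_{j−1} are convex.

*Proof.* Use a basis of X′ followed by x as a basis of X. The boundary minors are then affine functions of x.

A nonzero vector of X′ ∈ O_{j−1} cannot begin with j−1 zeros. So the ratio ⟨1,…,j⟩_X / ⟨1,…,j−1⟩_{X′} is defined and nonzero on the connected set O_j, and has constant sign there. Thus the common sign of the boundary minors is constant on each fibre of O_j.

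By Corollary 4(2), that fibre is open and closed in a convex set defined by strict affine inequalities. Hence it is convex. By (1), each fibre of B_j is an intersection of convex sets. ∎

**Lemma 6.** If B_j → B_{j−1} has contractible fibres and F_j is negligible, then F_{j−1} is negligible.

*Proof.* Let U ⊂ B_{j−1} be open. The preimages of U and of U ∩ O_{j−1} in B_j have the same intersection with O_j. So the inclusion between these preimages is a weak equivalence. Apply (T1). ∎

**Corollary 7.** B₃ is contractible, F₃ is negligible in B₃, and O₂ is contractible.

*Proof.* By [L, Theorem 1.1], (B₄,F₄) is a ball with its boundary sphere. The first two claims follow from Lemmas 5 and 6 and (T1).

The set O₁ is an open ball by [KW, Corollary 6.18]. The set O₂ is open in an affine bundle over O₁ and has nonempty convex fibres. So it admits a section and deformation retracts onto it. ∎

## 5. Inward flows for m = 3

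Let X ∈ B₃ and X′ = π(X) ∈ B₂. Write X = X′ + ℝx, and let y₁,…,yₙ ∈ ℝ² be the columns of X′. Call X *regular* if det(y_i,y_{i+1}) ≠ 0 for 1 ≤ i < n. Since O₂ is dense in B₂, these determinants then have a common sign, which we take to be positive. If X′ ∈ O₂, then X is regular and y₁, yₙ are independent.

**Lemma 8.** Let X be regular.

1. The map τ ↦ τ|_X sends 𝔧₊ onto Hom(X, ℝⁿ/W₃).
2. If X′ ∈ O₂, the map τ ↦ (τ|_{X′}, τx) sends 𝔧₊ onto Hom(X′, ℝⁿ/X′) ⊕ ℝⁿ/W₃.

*Proof.* Define J ∈ 𝔧 to have zero first and last rows, and

(Jv)_i = det(y_i,y_{i+1})v_{i−1} − det(y_{i−1},y_{i+1})v_i + det(y_{i−1},y_i)v_{i+1}

for 1 < i < n. Then ker J = X′, and f = Jx ≠ 0 has entries f_i = ⟨i−1,i,i+1⟩. Regard f as indexed by 2,…,n−1. We claim that

var⁺(f) ≤ k.  (2)

The matrix e^{tJ} is TNN for t > 0, by (P5) and a limit. So e^{−tJ}X ∈ B(e^{−tJ}W₃) for small t > 0. The consecutive minors of this plane form the vector f_t = e^{−tJ₀}f, where J₀ is the central (n−2)×(n−2) block of J. The matrix e^{tJ₀} is totally positive. Hence var⁺(f) ≤ var(f_t) ≤ k, by (P4) and Corollary 4(3). This proves (2).

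In either part of the lemma, the image of 𝔧₊ is a convex cone. If it is proper, some nonzero functional is nonnegative on it. Let p, q be a basis of X′. The functional has the form

τ ↦ κ·τx + a·τp + b·τq,

with κ ∈ W₃^⊥. In part (1) we have a, b ∈ W₃^⊥, and in part (2) we have a, b ∈ X′^⊥.

Put v^i = κ_i x + a_i p + b_i q. The functional equals Σ_{i,j} τ_{ij}v^i_j. So v^i_i = 0 and v^i_{i±1} ≥ 0. For 1 < i < n it follows that

κ_i f_i = (Jv^i)_i ≥ 0.

By (2), var(κ) ≤ k+2. Since dim W₃ = k+3, (P1) gives κ = 0.

Now (Jv^i)_i = 0 for 1 < i < n. So v^i ∈ X′ vanishes at i−1, i and i+1, and regularity gives v^i = 0. Thus a and b are supported on {1,n}. In part (1) they vanish by (P1). In part (2) they vanish because y₁ and yₙ are independent. So the functional is zero, a contradiction. ∎

**Proposition 9.**

1. F₃ is a topological (3k−1)-manifold near each of its regular points.
2. Over O₂, both B₃ → B₂ and F₃ → B₂ are locally trivial bundles. The fibre of the first is a compact k-manifold, and the fibre of the second is its boundary.
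3. All fibres of B₃ → B₂ are contractible. Consequently B₂ is contractible and F₂ is negligible.

*Proof.* (1) Let X₀ ∈ F₃ be regular. By Lemma 8(1), the spaces {τ ∈ 𝔧 : τX ⊂ W₃} form a smooth vector bundle near X₀ in Gr₃(W₃), and the fibre at X₀ meets 𝔧₊. Choose a local smooth section τ(X) ∈ 𝔧₊.

Letting −τ(X) act on X defines a smooth vector field on Gr₃(W₃) near X₀. By (P5), its flow satisfies φ_t(X) = g^{−1}X for t > 0, with g totally positive and depending on t and X. By (P4) and Corollary 4, φ_t sends points of B₃ into O₃ for t > 0.

In particular the field does not vanish at X₀, and φ_{−t}(X₀) ∉ B₃ for small t > 0. So in a small flow box with coordinates (s,t),

B₃ = {t ≥ h(s)} and O₃ = {t > h(s)}

for some function h. Since B₃ is closed and O₃ is open, h is continuous. Thus F₃ is locally the graph of h.

(2) If π(X₀) ∈ O₂, Lemma 8(2) lets us also require that τ(X) preserve π(X). The flow then preserves the fibres of π. We can take s = (s′,s″) with π = s′. In the coordinates (s′, s″, t − h(s)), both B₃ and F₃ are products over s′. At points of O₃, π is a smooth submersion. Both maps are proper, so (T2) applies.

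(3) The part of B₃ over O₂ is open and contains O₃, so it is weakly contractible by Corollary 7. The base O₂ is contractible. By (2), the fibres over O₂ are contractible. This holds for every positive pair W₂ ⊂ W₃.

Now let X′ ∈ B₂ be arbitrary, with fibre Q. For small t > 0, let Q_t be the image under g_t of the fibre of B(g_t^{−1}W₃) over g_t^{−1}X′ ∈ O(g_t^{−1}W₂). Each Q_t is compact and contractible. By (P4) and equation (1), these sets decrease to Q as t ↓ 0. Since Q is a neighbourhood retract, it is a retract of some Q_t. Hence Q is contractible.

The last assertions follow from (T1) and Lemma 6. ∎

## 6. Proof of Theorem A(1)

The cases k = 1 and n = k+3 are known, so let k ≥ 2 and n ≥ k+4. By Corollary 7 and (T3), F₃ is a polyhedral homology (3k−1)-manifold. It remains to show that F₃ and the links of its points are simply connected.

For N ⊂ B₂, put F_N = F₃ ∩ π^{−1}(N).

**Lemma 10.** If N ⊂ B₂ is open, weakly contractible and meets F₂, then F_N is simply connected. In particular, F₃ is simply connected.

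*Proof.* The map F_N → N is proper. Over a point of F₂, its fibre is the whole fibre of B₃, which is contractible. Over a point of O₂, its fibre is the boundary of a compact contractible manifold of dimension k ≥ 2, which is connected. So F_N is connected.

Take a covering of F_N. Let N′ ⊂ N be the set of points over whose fibre the covering is trivial. Each fibre is a deformation retract of a neighbourhood. By properness, each point of N′ therefore has a neighbourhood U such that the covering is trivial over F_U. So N′ is open.

The set N′ contains N ∩ F₂, so it meets the dense set N ∩ O₂. By Proposition 9(2), N′ ∩ O₂ is open and closed in N ∩ O₂. The latter is connected because F₂ is negligible. Hence N′ = N.

Since the fibres are connected, the transition functions between the trivializations over the sets F_U are constant on fibres. So the covering is pulled back from a covering of N, and is trivial. ∎

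By Proposition 9(1), links at regular points are simply connected. For the other points we use a smaller amplituhedron.

**Lemma 11.** Let X₀ ∈ B₃ be nonregular, and let Q be the fibre of B₃ → B₂ through X₀. There is a compact semialgebraic set Φ with Q ⊂ Φ ⊂ F₃, in which the link of X₀ is simply connected.

*Proof.* Let X′ = π(X₀). Some nonzero u supported on {i,i+1} is orthogonal to X′. By Lemma 1 applied to W₂, every TNN k-plane V ⊥ X′ contains u.

Suppose u_iu_{i+1} < 0. For a (k−1)-set L avoiding i and i+1, the nonnegative minors Δ_{L∪i}(V) and Δ_{L∪(i+1)}(V) are the same multiple of u_i and u_{i+1}. So both vanish. Minors avoiding both indices also vanish. Hence e_i ∈ V, and we may replace u by e_i. After rescaling and renaming i, we can therefore assume u = e_i + γe_{i+1} with γ ≥ 0, where γ = 0 if i = n.

Put Φ = {X ∈ B₃ : X ⊥ u}, which contains Q. By Lemma 1, its preimage in Gr^{≥0}_{k,n} is {V : u ∈ V}. This contains no positive plane, so Φ ⊂ F₃.

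Send such a V to V ∩ e_i^⊥, delete coordinate i, and negate the later coordinates. The resulting (k−1)-plane has Plücker coordinates Δ_{L∪i}(V), so it is TNN. Every TNN (k−1)-plane arises: undo the sign change, adjoin e_i, and apply the TNN elementary matrix sending e_i to u.

Let Z have row span W₃. Let Z̄ have columns Z_j for j < i and −Z_j for j > i, taken modulo Zu. Up to a common sign, its maximal minors are Δ_{L∪i}(Z) + γΔ_{L∪(i+1)}(Z) > 0, where a repeated index gives zero. So Y ↦ Y/ℝZu identifies Φ with 𝒜_{n−1,k−1,3}(Z̄).

The link of a boundary point of this amplituhedron is contractible by Corollary 7. The link of an interior point has the homotopy type of S^{3k−4}, and 3k−4 ≥ 2. ∎

Let X₀, Q and Φ be as in the lemma, and put X′ = π(X₀). Then X′ ∈ F₂. Triangulate F₃ with X₀ a vertex and with Q and Φ subcomplexes. Let C be the open star of X₀, with radial coordinate r ∈ [0,1), and put C_ρ = {r < ρ}. The link is a homology sphere, hence connected. Let E → C∖X₀ be the universal covering. We show that E has one sheet.

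By Lemma 11, E is trivial over (C ∩ Φ)∖X₀. So it is trivial over an open regular neighbourhood R of (C ∩ Q)∖X₀ in C∖X₀. Define the open sets

U₁ = C_{2/3}∖X₀, U₂ = (R ∪ (F₃∖cl C_{2/3}))∖cl C_{1/3}.

Since U₁ ∩ U₂ ⊂ R, we can glue E over U₁ to a trivial covering over U₂.

The set U₁ ∪ U₂ ∪ {X₀} is a neighbourhood of Q in F₃. By properness it contains F_N for some contractible open neighbourhood N of X′ in B₂. The set N∖X′ is weakly contractible because F₂ is negligible. It meets F₂, since the closure of an open set in a manifold of dimension at least 2 has no isolated boundary points.

By Lemma 10, the glued covering is trivial over F_{N∖X′} = F_N∖Q. Hence E is trivial over C_ρ∖Q for small ρ.

On the other hand, the total space of E over C_ρ∖X₀ is a connected polyhedral homology (3k−1)-manifold. The preimage of Q has dimension at most k, so codimension at least 2. Removing it leaves a connected space. A connected trivial covering has one sheet.

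So the link of X₀ is simply connected, and B₃ is a closed ball by (T3). ∎

## 7. Proof of Theorem A(2)

We use the contractive flow method of [GKL] and [BK]. The new step is that every Z of corank three admits such a flow.

Let D = diag(1,−1,1,…). By (P1), DW^⊥ is a positive 3-plane. Represent it by columns b₁,…,bₙ ∈ ℝ³ with positive ordered minors. Choose a linear map h₁ with h₁b₁ = b₂ and h₁bₙ = b_{n−1}, and put

h(b) = det(b₁,b,bₙ)(b₁+bₙ) + εh₁(b).

For 1 < i < n, we have det(b₁,b_i,bₙ) > 0. By Cramer's rule, b₁+bₙ has positive first and third coordinates in the basis b_{i−1}, b_i, b_{i+1}. Also hb₁ = εb₂ and hbₙ = εb_{n−1}. So for small ε > 0,

hb_i = Σ_j T_{ij}b_j with T ∈ 𝔧₊.

Thus T preserves DW^⊥, and τ = −DTD ∈ 𝔧₊ preserves W^⊥ = ker Z.

By the oscillation theorem [GK], τ has real eigenvalues μ₁ > … > μₙ, and its jth eigenvector has j−1 sign changes. Nonzero combinations of the last n−k eigenvectors have at least k sign changes. By (P1), ker Z is spanned by the last three eigenvectors, and every TNN k-plane is complementary to the span of the last n−k.

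In eigenvector coordinates on ℝⁿ/ker Z, the amplituhedron is therefore a compact subset of the affine chart of matrices (I_k | M). The flow e^{tτ} acts on this chart by

M_{ij} ↦ e^{t(μ_{k+j}−μ_i)}M_{ij},

which is a contractive flow. For t > 0 it sends the amplituhedron into the open set Z(Gr^{>0}_{k,n}), whose closure is the amplituhedron.

If a contractive flow sends the closure of a bounded open set into that set for all t > 0, then the closure is a closed ball [GKL, Lemma 2.3]. This completes the proof. ∎

## 8. Proof of Theorem B(2)

We prove the statement by induction on k, with the additional property that Y₁ ∈ Z(Gr^{>0}_{k,n}).

### The case k = 2

Here n ≥ m+3. By (P2), W contains a vector v with signs

(0^{m−5}, −, +, 0, −, +, 0, 0, +^{n−m−3}, 0),

since this pattern has var⁺ = m+1. Note that v has exactly m−1 zeros. Let φ be the functional on ℝ^{m+2} with φ(Zq) = v·q. Define

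α = v_{m−3}e_{m−4} − v_{m−4}e_{m−3}, β = v_m e_{m−1} − v_{m−1}e_m,

E = span(e₁,…,e_{m−5}, α, e_{m−2}, β), E′ = E + span(e_{m+1}, e_{m+2}, eₙ).

The space E′ is orthogonal to v. It is spanned by m+1 nonnegative vectors with successive disjoint supports. So its elements have at most m sign changes, and Z is injective on it. Hence Z(E′) = ker φ.

Choose a generic u ∈ E with u₁,…,u_m > 0. Let I ≠ [m] be an m-set. Some listed generator of E has support not contained in I. That support has at most two elements, and any m+2 columns of Z are independent. So Z(E) ⊄ span Z_I, and by genericity Zu ∉ span Z_I. Thus span(Zu, Z_I) is a hyperplane. It differs from ker φ, because v has only m−1 zeros.

The matrix with rows u, q has nonnegative maximal minors exactly when q lies in the cone

𝒞 = {q : q₁/u₁ ≤ … ≤ q_m/u_m, and q_j ≥ 0 for j > m}.

For q ∈ 𝒞,

v·q = Σ_{j∈{m−3,m}} u_jv_j(q_j/u_j − q_{j−1}/u_{j−1}) + Σ_{j>m} v_jq_j ≥ 0.  (3)

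The set 𝒞 ∩ E′ has nonempty interior in E′. Choose q in it generically, so that Zq ∉ span Z_{[m]} and

det(Zu, Zq, Z_I) ≠ 0 for all I ≠ [m].  (4)

Take z close to Zq with φ(z) < 0. We claim that span(Zu, z) is not in the amplituhedron.

Suppose it equals Z(V) with V TNN. By Lemma 1, V = span(u,q′) for some q′ ∈ 𝒞. Write Zq′ = sz + s′Zu, where s ≠ 0. Applying φ and using (3) gives s < 0.

Now let I₀ consist of the last m indices. By the Cauchy–Binet formula, det(Zu, Zq″, Z_{I₀}) ≥ 0 for every q″ ∈ 𝒞. Taking q″ = q and using (4) gives det(Zu, z, Z_{I₀}) > 0. Taking q″ = q′ then gives s ≥ 0. This contradiction proves the claim.

Choose Y₁ ∈ Z(Gr^{>0}_{2,n}) with a basis close to (Zu, Zq). By Cauchy–Binet, ⟨Y₁ [m]⟩ ≠ 0. The functional det(·, z, Z_{[m]}) is nonzero and vanishes at Zu. So there is a z′ arbitrarily close to Zu at which it has the sign of ⟨Y₁ [m]⟩.

The amplituhedron is closed, so Y₂ = span(z′, z) lies outside it. By (4), all other twistor coordinates of Y₁ and Y₂ are also nonzero and agree in sign.

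### The step from k−1 to k

Let Z̄ have columns Z₂,…,Zₙ taken modulo Z₁. It is positive, with parameters (n−1, k−1, m). By induction choose Ȳ₁ = Z̄(V̄), with V̄ positive, and Ȳ₂ ∉ 𝒜(Z̄) with the same nonzero twistor signs.

Lift their bases to tuples y¹, y² in ℝ^{k+m}, taking y¹ = Z(0 ⊕ V̄). Put

u_ε = Σ_i ε^{i−1}e_i, Y_j = span(Zu_ε, y^j).

For small ε > 0, three things hold.

*The point Y₁ is the image of a positive plane.* The minor of span(u_ε, 0 ⊕ V̄) on columns L has leading term ε^{min L−1}Δ_{L∖min L}(V̄), which is positive.

*The twistor signs agree.* Let i be the least index outside I. The leading term of ⟨Y_j I⟩ is

±ε^{i−1}⟨Ȳ_j (I∪{i})∖{1}⟩,

which is nonzero, and the sign ± does not depend on j.

*The point Y₂ is not in the amplituhedron.* Otherwise, letting ε → 0 along a sequence, span(Z₁, y²) = Z(V) for some TNN V. By Lemma 1, e₁ ∈ V. So V = ℝe₁ ⊕ V′ with V′ TNN on {2,…,n}, and Ȳ₂ = Z̄(V′). This contradicts the choice of Ȳ₂. ∎

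## References

[AHTT] N. Arkani-Hamed, H. Thomas, J. Trnka, *Unwinding the amplituhedron in binary*, JHEP (2018), arXiv:1704.05069.

[BGPZ] P. Blagojević, P. Galashin, N. Palić, G. Ziegler, *Some more amplituhedra are contractible*, Selecta Math. 25 (2019), article 8.

[BK] A. Bloch, S. Karp, *Gradient flows, adjoint orbits, and the topology of totally nonnegative flag varieties*, Comm. Math. Phys. 398 (2023), 1213–1289.

[CDR] R. Connelly, E. Demaine, G. Rote, *Straightening polygonal arcs and convexifying polygonal cycles*, Discrete Comput. Geom. 30 (2003), 205–239.

[Ga] P. Galashin, *Amplituhedra and origami, I: tree level*, arXiv:2410.09574.

[GK] F. Gantmacher, M. Krein, *Oscillation Matrices and Kernels and Small Vibrations of Mechanical Systems*, AMS Chelsea, 2002.

[GKL] P. Galashin, S. Karp, T. Lam, *The totally nonnegative Grassmannian is a ball*, Adv. Math. 397 (2022), 108123.

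[HJ] Hernandez Juan, *Topology of amplituhedra*, preprint (2026), as reported in [L].

[KW] S. Karp, L. Williams, *The m = 1 amplituhedron and cyclic hyperplane arrangements*, IMRN (2019), no. 5, 1401–1462.

[L] T. Lam, *The amplituhedron is a ball*, arXiv:2612.04015.

[PSW] M. Parisi, M. Sherman-Bennett, L. Williams, *The m = 2 amplituhedron and the hypersimplex: signs, clusters, tilings, Eulerian numbers*, arXiv:2104.08254.

[Si] L. Siebenmann, *Deformation of homeomorphisms on stratified sets*, Comment. Math. Helv. 47 (1972), 123–163.

[Sm] S. Smale, *A Vietoris mapping theorem for homotopy*, Proc. Amer. Math. Soc. 8 (1957), 604–610.
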